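\documentclass[12pt,letterpaper,leqno]{amsart}
\usepackage{amssymb,geometry,hyperref}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\tD}{\widetilde{D}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\pr}[1]{|#1\rangle\langle #1|}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Uniform in Time Derivation for $H^1$ Condensates]
{Uniform in Time Derivation of the 3D Cubic NLS for $H^1$ Condensates,
up to the Gross--Pitaevskii Scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ bosons on $\R^3$ with a repulsive pair interaction
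$N^{3\beta-1}V(N^\beta x)$, for every $0<\beta\le1$. For data of bounded energy
and an arbitrary $H^1$ condensate, we prove that the number of excited particles
is bounded by a constant times one plus its initial value, uniformly in $N$ and
in $t\in\R$. No decay, smallness, or convergence of the energy is assumed. The
proof rests on an interaction Morawetz estimate for the excited particles. We
also prove convergence in the energy norm uniformly in time, and we show that
the sharp $H^1$ rate of the Hartree to NLS limit is $N^{-\beta}\ln N$.
\end{abstract}
\maketitle

\section{Introduction}

This paper shows that $H^1$ regularity suffices for a quantitative derivation of
the defocusing cubic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
i\partial_t\phi=-\Delta\phi+b|\phi|^2\phi\ \text{ in }\R^{3+1},\qquad\phi(0)=\phi_0,
\end{equation}
on the whole time axis and for the whole range of scalings. The microscopic
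dynamics is $i\partial_t\psi_N=H_N\psi_N$, where
\[
H_N=\sum_{j=1}^N-\Delta_{x_j}+\sum_{i<j}U(x_i-x_j),\qquad
U(x)=N^{3\beta-1}V(N^\beta x),\qquad0<\beta\le1 .
\]
The coupling constant is $b=\int V$ if $\beta<1$. In the Gross--Pitaevskii case
$\beta=1$ it is $8\pi$ times the scattering length of $V$. We write
$\Gamma_N=\{\gamma_N^{(k)}\}$ for the marginal densities of $\psi_N$, and put
\[
S_j=\langle\nabla_{x_j}\rangle,\qquad
S^{(1,k)}\gamma=S_1\cdots S_k\,\gamma\,S_1\cdots S_k,\qquad
\|\Gamma\|_{H^1_Z}=\sum_{k\ge1}Z^{-k}\|S^{(1,k)}\gamma^{(k)}\|_{L^2}.
\]
Let $\Gamma[\phi]=\{\pr\phi^{\otimes k}\}$. The customary conditions on the data
are these.
\begin{itemize}
\item[(a)] $\psi_N(0)$ is symmetric, $\phi_0\in H^1(\R^3)$, and both have $L^2$ norm one.
\item[(b)] $\ip{\psi_N(0)}{(H_N/N)^k\psi_N(0)}\le E_0^k$ for all $k$. Equivalently,
$\psi_N(0)$ lies in the spectral subspace $H_N/N\le E_0$.
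\item[(c)] $\|\Gamma_N(0)-\Gamma[\phi_0]\|_{H^1_{Z_0}}\to0$ for some $Z_0>2E_0$.
\end{itemize}
Under (a)--(c), for smooth even $V\ge0$, X.~Chen and Holmer
\cite[Theorem 1.1]{CH} obtained
\begin{equation}\label{CHrate}
\begin{aligned}
\sup_{t\in[0,T_0]}\|\Gamma_N(t)-\Gamma[\phi(t)]\|_{H^1_Z}
\lesssim{}&\|\Gamma_N(0)-\Gamma[\phi_0]\|_{H^1_{Z/2}}\\
&+N^{\frac52\beta-1}+N^{-\beta}(\ln N)^7
\end{aligned}
\end{equation}
with $T_0\sim E_0^{-2}$ and $Z\sim E_0$. This is a rate at $H^1$ regularity, for
$\beta<2/5$ and for a short time. Our main theorem gives a rate of condensation
with neither restriction, for interactions whose force is repulsive:
\begin{itemize}
\item[(R)] $V\in C_c^\infty(\R^3)$ is nonnegative, radial, and nonincreasing in $|x|$.
\end{itemize}
Let $f_0$ solve $(-2\Delta+U)f_0=0$ with $f_0\to1$ at infinity. As in \cite{BOS},
the intermediate dynamics is the Hartree type NLS (H-NLS)
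\begin{equation}\label{HNLS}
i\partial_t\phi^\kappa=-\Delta\phi^\kappa+(\kappa*|\phi^\kappa|^2)\phi^\kappa,
\qquad\phi^\kappa(0)=\phi_0,
\end{equation}
with the kernel $\kappa_N=(N-1)Uf_0$. Write $\phi_N=\phi^{\kappa_N}$. The
fraction of excited particles is
\[
\alpha_N(t)=1-\ip{\phi_N(t)}{\gamma_N^{(1)}(t)\phi_N(t)} .
\]
Note that $\alpha_N(0)\le Z\|\Gamma_N(0)-\Gamma[\phi_0]\|_{H^1_Z}$ for every $Z$.

\begin{theorem}[Main Theorem]\label{T:main}
Let $0<\beta\le1$ and assume (R) and (a). Let $\|\phi_0\|_{H^1}\le\Lambda$ and
$E\ge1$. There is $C=C(V,\beta,\Lambda,E)$ such that, for all $N\ge2$,
\[
\sup_{t\in\R}\alpha_N(t)\le C\Big(\alpha_N(0)+\frac1N\Big)
+2\,\|\mathbf 1_{(E,\infty)}(H_N/N)\psi_N(0)\|^2 .
\]
In particular, under (b) we have
$\sup_{t\in\R}\alpha_N(t)\lesssim\alpha_N(0)+N^{-1}$.
\end{theorem}

The order $N^{-1}$ corresponds to a bounded number of excited particles, which
is the optimal rate of condensation in the sense of \cite{BS}. For every
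normalized $\phi_0\in H^1$ there are data satisfying (b) with
$\alpha_N(0)\lesssim N^{-1}$. By Lemma \ref{L:comm}, it is enough to apply a
smooth energy cutoff to $\phi_0^{\otimes N}$ and normalize.

\begin{corollary}[Convergence to the NLS]\label{C:NLS}
Let $0<\beta\le1$ and assume (R) and (a).

(i) Under (b), for all $k\le N$,
\[
\sup_{t\in\R}\Tr\big|\gamma_N^{(k)}(t)-\pr{\phi(t)}^{\otimes k}\big|
\lesssim\sqrt k\,\big(\alpha_N(0)^{1/2}+N^{-1/2}+r_N\big),
\]
where $r_N=N^{-\beta}\ln N+N^{\beta-1}$ if $\beta<1$, and $r_N=0$ if $\beta=1$.

(ii) Suppose only that $\ip{\psi_N(0)}{H_N\psi_N(0)}\lesssim N$ and
$\alpha_N(0)\to0$. Then the left side tends to zero for each $k$.
\end{corollary}

If the energy converges, so do the marginals in the energy norm. Let
\[
\varepsilon_N=\alpha_N(0)+\Big|\frac{\ip{\psi_N(0)}{H_N\psi_N(0)}}N
-\|\nabla\phi_0\|_2^2-\frac b2\|\phi_0\|_4^4\Big|+N^{-\beta}+N^{\beta-1}.
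\]

\begin{theorem}[Energy Norm]\label{T:energy}
Assume (R), (a) and $\varepsilon_N\to0$. Suppose that either $k=1$ and $\beta<1$,
or $k\ge2$, $\beta<3/5$ and (b) holds. Then
\[
\sup_{t\in\R}\Tr\big|S^{(1,k)}\big(\gamma_N^{(k)}(t)-\pr{\phi(t)}^{\otimes k}\big)\big|
\longrightarrow0 .
\]
If moreover (b) holds and $\phi_0\in H^s$ with $1<s\le2$, the left side is
$O(\varepsilon_N^{(s-1)/(2sk)})$.
\end{theorem}

The case $k=1$ covers all product states $\phi_0^{\otimes N}$ with
$\phi_0\in H^1$. Given the a priori bound
$\|S^{(1,k)}\gamma_N^{(k)}(t)\|_{L^2}\le C^k$ used in \cite{CH}, the theorem and
dominated convergence also yield convergence in $L^\infty(\R;H^1_Z)$ for large $Z$.

To pass from \eqref{HNLS} to \eqref{NLS}, we determine the exact rate in the
bi-scattering theorem \cite[Theorem 1.4]{CH}. Condition (R) plays no role here.

\begin{theorem}[Sharp bi-scattering]\label{T:bi}
Fix $b\ge0$ and $1\le s\le2$.

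(i) Let $\kappa$ be real and even with $\int(1+|x|^2/\ell^2)|\kappa|\le\Lambda$,
and let $\|\phi_0\|_{H^s}\le\Lambda$. If $\ell+|b-\int\kappa|$ is small enough,
then $\|\phi^\kappa\|_{L^\infty_tH^1\cap L^2_tW^{1,6}}\lesssim1$ on $\R$, and
\[
\|\phi^\kappa-\phi\|_{L^\infty(\R;H^1)}\lesssim\Big|b-\int\kappa\Big|+
\begin{cases}\ell\ln(1/\ell),&s=1,\\ \ell^s,&1<s\le2.\end{cases}
\]
The threshold and the constants depend only on $b,s,\Lambda$.

(ii) Let $V\ge0$ be an even nonzero Schwartz function,
$\kappa=\ell^{-3}V(\cdot/\ell)$ and $b=\int V$. For each small $\ell$ there is
$\phi_0$ with $\|\phi_0\|_2=1$ and $\|\phi_0\|_{H^1}\lesssim1$ such that
$\|\phi^\kappa(\ell)-\phi(\ell)\|_{H^1}\gtrsim\ell\ln(1/\ell)$.
\end{theorem}

Thus the rate $N^{-\beta}$, put forward in \cite{CH} as the optimal one, fails on
bounded subsets of $H^1$ by exactly one logarithm. Extra regularity removes the
logarithm.

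\begin{corollary}[Improved Short Time Rate]\label{C:short}
Under the hypotheses of \cite[Theorem 1.1]{CH}, with $\int(1+|x|^2)V<\infty$ and
$N$ large, the term $N^{-\beta}(\ln N)^7$ in \eqref{CHrate} can be replaced by
$N^{-\beta}\ln N$. If $\phi_0\in H^s$ with $1<s\le2$, it can be replaced by
$N^{-s\beta}$.
\end{corollary}

We do not prove that \eqref{CHrate} itself holds on all of $\R$. Our uniform in
time results use (R), and in the energy norm they come with a rate only when
$s>1$.

Let us place these results among the earlier ones. Erd\H os, Schlein and Yau
\cite{ESY1,ESY2} derived \eqref{NLS}, including the case $\beta=1$, by a
compactness argument that gives no rate. Pickl \cite{P} obtained a rate
$N^{-\eta}$, for some $\eta>0$, for $H^2$ condensates and data whose energy
converges. His bound is uniform in time when
$\|\phi\|_\infty+\|\nabla\phi\|_{6,\mathrm{loc}}$ is integrable in $t$. For
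$\beta=1$, Benedikter, de Oliveira and Schlein \cite{BOS} proved the trace norm
rate $N^{-1/2}$ for correlated Fock space data. Brennecke and Schlein \cite{BS}
proved the condensation rate $N^{-1}$ for $\phi_0\in H^4$. Their bound contains
the initial energy error and grows doubly exponentially in time. Another proof
of this rate is due to Brennecke and Kroschinsky \cite{BK}.

Time independent rates were obtained by Dietze and Lee \cite{DL} for small
$\beta$, and by Chong, Lee and Sun \cite{CLS} in the Gross--Pitaevskii regime;
see also \cite{NRS} for the Bogoliubov dynamics. These works rely on decay in
time of the condensate, whereas a general $H^1$ solution has no rate of decay.
To our knowledge, Theorem \ref{T:main} is new for $\beta=1$ even on a bounded
time interval, both because $\phi_0$ is only in $H^1$ and because the energy
need not converge.

\subsection{Outline of the Proof}

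We count excited particles with the projections of Pickl \cite{P}. Two terms in
$\alpha_N'$ are difficult. The first is cubic in the excitations, and it is
usually controlled through the convergence of the energy. We control it by a
space-time bound. The model is the interaction Morawetz inequality
$\|v\|_{L^4_{t,x}}^4\lesssim\|v\|_2^3\|\nabla v\|_2$ of \cite{CKSTT}, whose right
side is small if $v$ has small mass and bounded energy. Grillakis and Margetis
\cite{GM} proved inequalities of this kind for the full $N$-body wave function,
and the sign that we use in the three-body term is theirs; see also \cite{CGMZ}.
What is new is a \emph{relative} inequality, for the excited part of a pair with
its correlation subtracted, whose right side is $\alpha_N+N^{-1}$.

The second term creates pairs out of the condensate. We remove it by adding a
two-body correction to $\alpha_N$. The singular part of the correction is that of
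\cite{P,BK}. The rest solves a two-body Schr\"odinger equation, in the spirit of
the pair excitation function of \cite{GMM}. Every remaining error is then a
product of two functions in $L^2_t$, so Strichartz bounds take the place of decay.

Theorem \ref{T:main} is proved in \S\ref{S:N}. Theorem \ref{T:bi} is proved in
\S\ref{S:NLS}, independently of \S\ref{S:N}. The remaining statements are proved
in \S\ref{S:energy}, and the appendix collects four lemmas.

\section{Comparing the $N$-body Dynamics and the H-NLS}\label{S:N}

In this section $\phi=\phi_N$, $\kappa=\kappa_N$, $\ell=N^{-\beta}$ and $n=N-1$.
Inner products are antilinear in the first slot. Since $\alpha_N\le1$, we may take
$N$ large. Let $V$ be supported in $|x|\le r_0$. We have $0\le f_0\le1$ and
$w_0:=1-f_0=(8\pi|x|)^{-1}*(Uf_0)$. Hence
\begin{equation}\label{w0}
0\le w_0\lesssim\frac1{N(|x|+\ell)},\qquad|\nabla w_0|\lesssim\frac1{N(|x|+\ell)^2}.
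\end{equation}
It follows that $|b-\int\kappa|\lesssim N^{\beta-1}$ if $\beta<1$. If $\beta=1$,
scaling gives $\int\kappa=(1-N^{-1})b$. So Theorem \ref{T:bi}(i) applies, and
\begin{equation}\label{sigma}
\sup_t\|\phi\|_{H^1}\lesssim1,\qquad\int_\R\sigma^2\,dt\lesssim1,\qquad
\sigma(t):=\|\phi(t)\|_{\infty}+\|\phi(t)\|_{W^{1,6}} .
\end{equation}
Put $W=\kappa*|\phi|^2$, $h=-\Delta+W$, $p=\pr\phi$ and $q=1-p$. Subscripts
indicate the variables on which an operator acts. We have
$\partial_tp=-i[h,p]$ and $\|W\|_\infty+\|\nabla W\|_3\lesssim\sigma^2$. Also put
$\hh=H_N/N$ and $\nn=N^{-1}\sum_jq_j$, so that
$\alpha_N=\ip{\psi_N}{\nn\psi_N}=\|q_1\psi_N\|^2$.

We first cut off the energy. Take $g,\tilde g\ge0$ with $g^2+\tilde g^2=1$ and
$g,1-\tilde g\in C_c^\infty(\R)$, such that $g=1$ on $[0,E]$ and $g=0$ on
$[2E,\infty)$. Then $\psi=g(\hh)\psi_N$ is again a solution, and $\|\psi\|\le1$.
Set
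\[
\alpha=\|q_1\psi\|^2,\qquad a=\alpha+N^{-1}.
\]
Lemma \ref{L:comm}(i) gives
$g(\hh)\nn g(\hh)+\tilde g(\hh)\nn\tilde g(\hh)=\nn+O(N^{-1})$, so
$a(0)\lesssim\alpha_N(0)+N^{-1}$. Moreover,
$\alpha_N(t)\le2\alpha(t)+2\|\mathbf 1_{(E,\infty)}(\hh)\psi_N(0)\|^2$. It
therefore suffices to prove
\begin{equation}\label{goal}
\sup_{t\in\R}a(t)\lesssim a(0).
\end{equation}
The function $\psi$ lies in every Sobolev space. The constants below depend on
$\phi_0$ only through $\Lambda$, so by approximation at fixed $N$ we may assume
the same of $\phi$. This justifies all the computations that follow. By Lemma
\ref{L:comm}(ii),
\begin{equation}\label{apriori}
\|S_i\psi\|\lesssim1,\qquad\|S_iq_j\psi\|\lesssim\sqrt a\quad(i\ne j).
\end{equation}

Let $0<\rho\le\frac12$ be a constant to be chosen. Let $w=\theta w_0$, where
$0\le\theta\le1$ is a smooth radial cutoff, equal to $1$ on $|x|\le\rho$ and to
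$0$ on $|x|\ge2\rho$. Put $f=1-w$. For large $N$ we have $Uf=Uf_0$ and
\begin{equation}\label{w}
\begin{gathered}
-2\Delta w=Uf+e,\qquad|e|\lesssim N^{-1}\mathbf 1_{|x|\le1},\\
\|w\|_2+\|\nabla w\|_{6/5}+\|\nabla w\|_{4/3}\lesssim N^{-1},\qquad
\|\nabla w\|_2\lesssim N^{-1/2}.
\end{gathered}
\end{equation}
Implicit constants may depend on $\rho$, but constants called $C_0$ do not. On
functions of several particles, $U,w,f,e$ without subscripts are evaluated at
$x=x_1-x_2$. We write $\nabla_{12}=\nabla_1-\nabla_2$.

Let $\Phi=\phi\otimes\phi$, and define $\Theta(x_3,\dots,x_N)$ by
$p_1p_2\psi=\Phi\Theta$. The main object is
\[
\chi=T\psi,\qquad T=q_1q_2+wp_1p_2 .
\]
With $\xi=(p_1q_2+q_1p_2)\psi$, we have the decomposition
\begin{equation}\label{decomp}
\psi=f\Phi\Theta+\xi+\chi .
\end{equation}
Hardy's inequality, \eqref{w0} and \eqref{w} give $\|w\Phi\|_2\le C_0N^{-1}$ and
$\|w\Phi\|_{H^1}\lesssim N^{-1/2}$. Since $q$ is bounded on $H^1$,
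\eqref{apriori} yields
\begin{equation}\label{chiH1}
\|S_1\chi\|+\|S_2\chi\|\lesssim\sqrt a .
\end{equation}
Let $\mu=\ell^{-3}\mathbf 1_{|x|\le r_0\ell}$, so that $NU\lesssim\mu$ and
$\int\mu\lesssim1$. Write $\|Y\|_{ij}=\|\mu(x_i-x_j)^{1/2}Y\|$, and define
\[
D^2=\|\chi\|_{12}^2+\ell^2\|\nabla_{12}\chi\|_{12}^2
+\int_{|x_1-x_2|\le1}\big(|\chi|^2+|\nabla_{12}\chi|^2\big),\qquad
\tD=D+\sigma\sqrt a .
\]

\begin{proposition}[Relative Morawetz estimate]\label{P:Mor}
On every compact interval $I$,
\[
\int_ID^2\,dt\lesssim\sup_Ia .
\]
\end{proposition}
\begin{proof}See \S\ref{S:Mor}.\end{proof}

\begin{proposition}\label{P:osc}
If $I$ is a compact interval and $\delta=\|\sigma\|_{L^2(I)}\le1$, then
\[
\sup_Ia-\inf_Ia\le(C_0\rho^{1/2}+C\delta)\sup_Ia .
\]
\end{proposition}
\begin{proof}See \S\ref{S:osc}.\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Fix $\rho$ with $C_0\rho^{1/2}\le\frac14$, and then $\delta_0\le1$ with
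$C\delta_0\le\frac14$. By \eqref{sigma}, $\R$ is a union of $O(1)$ closed
intervals on which $\|\sigma\|_{L^2}\le\delta_0$. Proposition \ref{P:osc},
applied to compact subintervals, gives $\sup a\le2\inf a$ on each of them. This
proves \eqref{goal}.
\end{proof}

\subsection{The Two-body and Three-body Parts}

Set
\[
H_{12}=h_1+h_2+U,\qquad\dd O=\partial_tO+i[H_{12},O],\qquad R=(N-2)U_{13}-W_1 .
\]
Suppose $O(t)$ acts on $(x_1,x_2)$ and commutes with their exchange. The symmetry
of $\psi$ gives
\begin{equation}\label{Heis}
\frac d{dt}\ip\psi{O\psi}=\ip\psi{(\dd O)\psi}+2i\ip\psi{[R,O]\psi}.
\end{equation}
We will often use the elementary bound
\begin{equation}\label{pmu}
\|p_iY\|_{ij}\lesssim\sigma\|Y\| .
\end{equation}
It implies $\|\xi\|_{12}\lesssim\sigma\sqrt a$ and, by \eqref{decomp},
$\|\psi\|_{12}\lesssim D+\sigma$.

\begin{lemma}[Two-body part]\label{L:two}
Let $F=(e-2\nabla w\cdot\nabla_{12})\Phi$. Then
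\[
(\dd T)\psi=i(-U\xi+F\Theta+Z),\qquad\|Z\|\lesssim N^{-1}\sigma(D+\sigma).
\]
\end{lemma}
\begin{proof}
Since $\partial_tp=-i[h,p]$, we have
\[
-i\,\dd T=[U,T]+(-2\Delta w-2\nabla w\cdot\nabla_{12})p_1p_2 .
\]
Write $[U,T]=U(T-1)+(1-T)U$. By \eqref{decomp}, $(T-1)\psi=-\xi-f\Phi\Theta$, and
the term $Uf\Phi\Theta$ cancels by \eqref{w}. This is the identity, with
$Z=(1-T)U\psi$. As $1-T=p_1+q_1p_2-wp_1p_2$, the adjoint of \eqref{pmu} gives
$\|Z\|\lesssim\|p_1U\psi\|\lesssim N^{-1}\sigma\|\psi\|_{12}$.
\end{proof}

\begin{lemma}[Three-body part]\label{L:three}
Let $O$ act on $(x_1,x_2)$.

(i) If $O=p_1O$, then $|\ip{R\psi}{O\psi}|\lesssim\sigma\tD\,\|O\psi\|$.

(ii) Suppose $O=q_2O$ and, for all $\Xi\in H^1(\R^6)$,
\[
\|(O\Xi)(x_1,\cdot)\|_{L^2_{x_2}}\le g(x_1)\|\Xi\|+c\,|\phi(x_1)|\,\|S_2\Xi\|.
\]
Then $|\ip{R\psi}{O\psi}|\lesssim\sqrt a\,\tD\,(\|g\|_6+\sigma\|g\|_2+c\sigma)$.
In particular, for $G\in L^2(\R^6)$,
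\begin{equation}\label{rankone}
|\ip{R\psi}{q_1q_2G\Theta}|\lesssim
\sqrt a\,\tD\,\big(\|G\|_{L^6_{x_1}L^2_{x_2}}+\sigma\|G\|_2\big).
\end{equation}
\end{lemma}
\begin{proof}
Use \eqref{decomp} in the variables $(x_1,x_3)$, writing $\xi_{13},\chi_{13}$ for
the corresponding terms. Since $nUf=\kappa$ and $p_3\kappa_{13}p_3=W_1p_3$,
\begin{equation}\label{Rpsi}
R\psi=\mu_{13}^{1/2}Z_1+Z_2+\tfrac{N-2}{n}\,q_3\kappa_{13}p_1p_3\psi ,
\end{equation}
where
\[
\mu_{13}^{1/2}Z_1=(N-2)U_{13}(\xi_{13}+\chi_{13}),\qquad
Z_2=-W_1(1-p_1p_3)\psi-n^{-1}W_1p_1p_3\psi .
\]
Here $Z_1$ is taken to vanish off the support of $\mu_{13}$. Both $Z_1$ and $Z_2$
are symmetric in $x_2,x_4,\dots,x_N$. They satisfy $\|Z_1\|\lesssim\tD$ and
$\|Z_2\|\lesssim\sigma\tD$.

(i) The first two terms of \eqref{Rpsi} are handled by Cauchy--Schwarz and
\eqref{pmu}. Since $p_1\kappa_{13}p_1=W_3p_1$, the third leads to
$\ip{q_3W_3p_1p_3\psi}{O\psi}$. Now $O\psi$ is symmetric in $x_3,\dots,x_N$. So
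Lemma \ref{L:sym} bounds this term by
$C\sigma^2(\|q_4\psi\|+N^{-1/2})\|O\psi\|\lesssim\sigma^2\sqrt a\,\|O\psi\|$.

(ii) Put $\Gamma=\|g\|_6+\sigma\|g\|_2+c\sigma$. For a function $\Xi$ of all $N$
variables, let $\varrho_\Xi(x_3)$ be the integral of $|\Xi|^2$ over the other
variables. The inequalities of Young and Sobolev give
\[
\iint\mu(x_1-x_3)g(x_1)^2\varrho_\Xi(x_3)\lesssim\|g\|_6^2\|\varrho_\Xi\|_{3/2}
\lesssim\|g\|_6^2\|S_3\Xi\|^2 .
\]
Hence $\|O\Xi\|_{13}+\sigma\|O\Xi\|\lesssim\Gamma(\|S_2\Xi\|+\|S_3\Xi\|)$. By
\eqref{apriori}, the right side is $O(\Gamma\sqrt a)$ for $\Xi=q_4\psi$ and
$O(\Gamma)$ for $\Xi=\psi$. Apply Lemma \ref{L:sym} in the variables
$x_2,x_4,\dots,x_N$ to $\mu_{13}^{1/2}O\psi$ and to $O\psi$. It shows that the
first two terms of \eqref{Rpsi} contribute $O(\tD\Gamma\sqrt a)$.

The third term leads to $\ip{\kappa_{13}p_1p_3q_2\psi}{Oq_3\psi}$. Let
$z=\varrho_{S_2q_3\psi}^{1/2}$, so that $\|z\|_2\lesssim\sqrt a$ by
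\eqref{apriori}. Cauchy--Schwarz in $x_2,x_4,\dots,x_N$ bounds the term by
\begin{multline*}
\sqrt\alpha\iint\kappa(x_1-x_3)|\phi(x_1)||\phi(x_3)|\big(g(x_1)+c|\phi(x_1)|\big)z(x_3)\\
\lesssim a\sigma\big(\|\phi\|_3\|g\|_6+c\sigma\big)\lesssim a\sigma\Gamma .
\end{multline*}
For \eqref{rankone}, take $O=|q_1q_2G\rangle\langle\Phi|$, $c=0$ and
$g(x_1)=\|G(x_1,\cdot)\|_2+|\phi(x_1)|\|G\|_2$.
\end{proof}

\subsection{The Morawetz Estimate / Proof of Proposition \ref{P:Mor}}\label{S:Mor}

The function $m_r(x)=(|x|^2+r^2)^{1/2}$ satisfies $\nabla^2m_r\ge r^2m_r^{-3}$
and $-\Delta^2m_r=15r^4m_r^{-7}$. Take
\[
m=m_\ell+m_1,\qquad A=-i(\nabla m\cdot\nabla_{12}+\Delta m),\qquad
M(t)=\ip\chi{A\chi},
\]
with $\nabla m$ and $\Delta m$ evaluated at $x=x_1-x_2$. The operator $A$ is
symmetric and commutes with the exchange of $x_1$ and $x_2$. We have
$|\nabla m|\le2$ and $|\Delta m|\lesssim(|x|+\ell)^{-1}$. So Hardy's inequality
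shows that $A:H^1(\R^6)\to L^2$ is bounded uniformly in $N$. By \eqref{chiH1},
\[
\|A\chi\|\lesssim\sqrt a,\qquad|M|\lesssim a .
\]
For a multiplication operator $B$ one has
$i[B,A]=-\nabla m\cdot\nabla_{12}B$, while
\[
i[-\Delta_1-\Delta_2,A]=-2\nabla_{12}\cdot(\nabla^2m)\nabla_{12}-2\Delta^2m .
\]
We apply \eqref{Heis} to $O=T^*AT$, and claim that, for some $c>0$,
\begin{equation}\label{Mprime}
M'\ge cD^2-C\sigma\sqrt a\,\tD .
\end{equation}
This gives $D^2\lesssim M'+C\sigma^2a$. Integrating over $I$ and using
\eqref{sigma} then proves the proposition.

\subsubsection{Estimate for the Two-body Part}
We have
\[
\ip\psi{(\dd O)\psi}=\ip\chi{i[H_{12},A]\chi}+2\Re\ip{A\chi}{(\dd T)\psi}.
\]
In the first term, the Laplacians contribute at least $cD^2$, by the bounds on
$m_\ell$ and $m_1$. The potential $U$ contributes the multiplier
$-2\nabla m\cdot\nabla U$, which is nonnegative by (R). The contribution of
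$W_1+W_2$ is $O(\|\nabla W\|_3\|S_1\chi\|^2)=O(\sigma^2a)$.

For the second term we use Lemma \ref{L:two}. Since
$\|A\chi\|_{12}\lesssim\ell^{-1}D$ and $N\ell\ge1$,
\[
|\ip{A\chi}{U\xi}|\lesssim N^{-1}\|A\chi\|_{12}\|\xi\|_{12}\lesssim D\sigma\sqrt a .
\]
The function $F$ is supported in $|x|\le1$, and $\|F\|_2\lesssim N^{-1/2}\sigma$
by \eqref{w}. Hardy's inequality on the unit ball gives
$\|\mathbf 1_{|x|\le1}A\chi\|\lesssim D$. Hence
$|\ip{A\chi}{F\Theta}|\lesssim D\sigma\sqrt a$. Finally,
$|\ip{A\chi}Z|\lesssim\sqrt a\,N^{-1}\sigma(D+\sigma)\le\sigma\sqrt a\,\tD$.

\subsubsection{Estimate for the Three-body Part}
Write $O=q_2Aq_2+O'$. Then $O'$ is symmetric, and
\begin{equation}\label{Oprime}
O'=-q_2Ap_1q_2+q_1q_2Awp_1p_2+p_1\big(p_2wAT-q_2Aq_1q_2\big).
\end{equation}
Since $R$ commutes with $q_2$,
\[
i\ip\psi{[R,q_2Aq_2]\psi}
=\int\nabla m(x_1-x_2)\cdot\big(\nabla W(x_1)-(N-2)\nabla U(x_1-x_3)\big)|q_2\psi|^2 .
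\]
The term with $W$ is $O(\|\nabla W\|_3\|S_1q_2\psi\|^2)=O(\sigma^2a)$. The
density $|q_2\psi|^2$ is symmetric in $x_1$ and $x_3$, so the term with $U$ equals
\[
-\frac{N-2}2\int\big(\nabla m(x_1-x_2)-\nabla m(x_3-x_2)\big)\cdot\nabla U(x_1-x_3)\,|q_2\psi|^2 .
\]
This is nonnegative, because $m$ is convex and $-\nabla U(x_1-x_3)$ is a
nonnegative multiple of $x_1-x_3$.

It remains to bound $\ip{R\psi}{O'\psi}$. We take the three terms of
\eqref{Oprime} in turn. Hardy's inequality in $x_2$ shows that $q_2Ap_1q_2$
satisfies the hypothesis of Lemma \ref{L:three}(ii) with $g=C|\nabla\phi|$ and
$c=C$. For the second term we use \eqref{rankone} with $G=A(w\Phi)$. Here
$\|G\|_2\lesssim1$ and
$|G|\lesssim(|\nabla w|+w/|x|)|\Phi|+|\nabla_{12}\Phi|$. Thus
\[
\|G(x_1,\cdot)\|_2\lesssim(1+\sigma)|\phi(x_1)|+|\nabla\phi(x_1)|,
\]
and the $L^6$ norm of the right side is $O(\sigma)$, since
$\|\phi\|_6\lesssim\min(1,\sigma)$. The third term, applied to $\psi$, has norm
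at most $\|A\chi\|+\|Aq_1q_2\psi\|\lesssim\sqrt a$, and Lemma \ref{L:three}(i)
applies. Each of the three contributions is $O(\sigma\sqrt a\,\tD)$. This proves
\eqref{Mprime}.\qed

\subsection{Removing the Pair Creation / Proof of Proposition \ref{P:osc}}\label{S:osc}

\subsubsection{The Derivative of $\alpha$}
With $B=nU-W_1$, we have $\alpha'=-2\Im\ip{p_1\psi}{Bq_1\psi}$. Insert
$1=p_2+q_2$ on both sides. The term
$\ip{p_1q_2\psi}{Bq_1p_2\psi}=n\ip{p_1q_2\psi}{Uq_1p_2\psi}$ is real by symmetry.
For the others, use $p_2\,nUf\,p_2=W_1p_2$ and $q_1q_2\psi=\chi-w\Phi\Theta$:
\begin{align*}
\ip{p_1p_2\psi}{Bq_1p_2\psi}&=n\ip{\Phi\Theta}{Uw\,q_1p_2\psi},\\
\ip{p_1p_2\psi}{Bq_1q_2\psi}&=n\ip{\Phi\Theta}{U\chi}-n\ip{\Phi\Theta}{Uw\Phi\Theta},\\
\ip{p_1q_2\psi}{Bq_1q_2\psi}&=-n\ip{p_1q_2\psi}{Uw\Phi\Theta}+O(\sigma\sqrt a\,\tD).
\end{align*}
Taking imaginary parts, we find
\begin{equation}\label{alphaprime}
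\alpha'=-2\Im\Pi+O(\sigma\sqrt a\,\tD),\qquad
\Pi:=n\ip{\Phi\Theta}{U(\chi+w\xi)} .
\end{equation}

\subsubsection{The Corrector}
Let $\zeta(t,x_1,x_2)$ vanish at the left endpoint of $I$ and solve
\[
(\partial_t-i\Delta_1-i\Delta_2)\zeta=inF .
\]
It is symmetric in $x_1,x_2$. Write $X=x_1+x_2$. For fixed $x$, the $L^2_X$ norm
of $|\Phi|+|\nabla_{12}\Phi|$ is $O(\sigma)$. It is also
$O(\|\phi\|_{W^{1,4}}^2)=O(\sigma^{3/2})$, and hence it is $O(\sigma^{5/4})$. By
\eqref{w},
\begin{equation}\label{F}
\|nF\|_{L^{6/5}_xL^2_X}\lesssim\sigma,\qquad
\|nF\|_{L^{8/5}_t(I)L^{4/3}_xL^2_X}\lesssim\delta^{5/4}\le\delta .
\end{equation}
By Minkowski's inequality, the three-dimensional homogeneous Strichartz
estimates \cite{KT} hold for $e^{it(\Delta_1+\Delta_2)}$ in the norms
$L^q_tL^r_{x_1}L^2_{x_2}$ and $L^q_tL^r_xL^2_X$. The exponents $(8/5,4/3)$ are
dual to an admissible pair, and $8/5<2$. So the Christ--Kiselev lemma \cite{CK}
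gives
\begin{equation}\label{zeta}
\sup_I\|\zeta\|_2+\|\tau\|_{L^2(I)}\lesssim\delta,\qquad
\tau(t):=\|\zeta\|_{L^6_{x_1}L^2_{x_2}}+\|\zeta\|_{L^6_xL^2_X}.
\end{equation}
Define
\[
\eta=-nw\Phi+\zeta,\qquad O=|\Phi\rangle\langle\eta|\,T,\qquad
J=\ip\psi{O\psi}=\ip{\eta\Theta}\chi .
\]
For $G\in L^2(\R^6)$, apply Lemma \ref{L:sym} to $\ip{q_2G\Theta}{q_1\psi}$, and
recall that $\|w\Phi\|_2\le C_0/N$. The result is
\begin{equation}\label{Gchi}
|\ip{G\Theta}\chi|\le C_0\|G\|_2\,a .
\end{equation}
By \eqref{w0}, $\|nw\Phi\|_2\le\|nw\|_2\|\phi\|_4^2\le C_0\rho^{1/2}$. Therefore
\begin{equation}\label{J}
|J|\le(C_0\rho^{1/2}+C\delta)\,a .
\end{equation}
Hardy's inequality also gives
$\|\eta\|_{L^6_{x_1}L^2_{x_2}}\lesssim\sigma+\tau$.

\subsubsection{The Derivative of the Corrector}
Call a term \emph{admissible} if it is $O((\sigma+\tau)\sqrt a\,\tD)$. We compute
$J'$ from \eqref{Heis}. We have $O=p_1O$, $\|O\psi\|\lesssim\sqrt a$, and
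\[
O^*\psi=q_1q_2\eta\Theta+\ip{w\Phi}\eta\,\Phi\Theta,\qquad
|\ip{w\Phi}\eta|\lesssim N^{-1}.
\]
Hence $\ip\psi{[R,O]\psi}$ is admissible, by Lemma \ref{L:three}(i) and
\eqref{rankone}.

For the two-body part, \eqref{HNLS} and \eqref{w} give
\[
(\partial_t+iH_{12})\Phi=iU\Phi,\qquad(\partial_t+iH_{12})(w\Phi)=i(U\Phi+F).
\]
It follows that $(\partial_t+iH_{12})\eta=-inU\Phi+i(U+W_1+W_2)\zeta$. Together
with Lemma \ref{L:two}, this yields
\begin{align*}
-i\ip\psi{(\dd O)\psi}=\Pi&+\ip\psi{UO\psi}+\ip{\eta\Theta}Z-\ip{\zeta\Theta}{U(\chi+\xi)}\\
&-\ip{(W_1+W_2)\zeta\Theta}\chi+\ip\zeta F\|\Theta\|^2-n\ip{w\Phi}F\|\Theta\|^2 .
\end{align*}
We check that the imaginary part of each of the six terms after $\Pi$ is
admissible.

The first two are $O(N^{-1}\sigma(D+\sigma))$, by \eqref{pmu} and Lemma
\ref{L:two}. For the third, note that
$\|\zeta\Theta\|_{12}\lesssim\|\mu\|_{3/2}^{1/2}\tau\lesssim N^{1/2}\tau$. So the
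third is $O(N^{-1/2}\tau\tD)$. The fourth is $O(\sigma^2a)$ by \eqref{Gchi}. The
fifth is $O(N^{-1}\tau\sigma)$ by \eqref{F}. For the sixth, put
$j=\Im(\bar\phi\nabla\phi)$. Since $\ip{w\Phi}{e\Phi}$ is real, symmetry and an
integration by parts in $x_2$ give
\begin{align*}
\Im\ip{w\Phi}F&=-2\iint\nabla(w^2)(x_1-x_2)\cdot j(x_1)\,|\phi(x_2)|^2\\
&=-2\iint w^2(x_1-x_2)\,j(x_1)\cdot\nabla|\phi|^2(x_2).
\end{align*}
Both $j$ and $\nabla|\phi|^2$ are $O(\sigma)$ in $L^2$. Thus
$n|\Im\ip{w\Phi}F|\lesssim n\|w\|_2^2\sigma^2\lesssim N^{-1}\sigma^2$.

We have shown that $\Re J'+\Im\Pi$ is admissible. By \eqref{alphaprime},
\[
|(\alpha-2\Re J)'|\lesssim(\sigma+\tau)\sqrt a\,(D+\sigma\sqrt a).
\]
By Proposition \ref{P:Mor} and \eqref{zeta}, the integral of the right side over
$I$ is $O(\delta\sup_Ia)$. Combining this with \eqref{J} completes the proof.\qed

\section{Comparing the H-NLS and the NLS}\label{S:NLS}

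We prove Theorem \ref{T:bi}. From now on $\phi$ solves \eqref{NLS}. We use the
scattering theorem of \cite{GV,CKSTT} in the following form: every admissible
Strichartz norm of $\langle\nabla\rangle\phi$ on $\R$ is bounded in terms of $b$
and $\|\phi_0\|_{H^1}$. In particular $\phi\in L^2_tL^\infty_x$. Since
$\||\phi|^2\phi\|_{H^s}\lesssim\|\phi\|_\infty^2\|\phi\|_{H^s}$, Gronwall's
inequality gives
\begin{equation}\label{L1}
\|\phi\|_{L^\infty_tH^s}+\||\phi|^2\phi\|_{L^1_tH^s}\lesssim1 .
\end{equation}
By Duhamel's formula, $\phi$ is then an absolutely convergent superposition of
free $H^s$ waves, each restricted to a time interval. By Minkowski's inequality,
$\phi$ may replace any free $H^s$ wave in Lemma \ref{L:bil}.

Let $\mathcal X=L^\infty_tH^1\cap L^3_tW^{1,18/5}$, and let $\omega$ be $\kappa$
minus the point mass of weight $\int\kappa$ at the origin. As $\kappa$ is even,
$|\hat\omega(\xi)|\lesssim\min(1,\ell^2|\xi|^2)$. We first estimate
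\[
\mathcal F(t)=\int_0^te^{i(t-t')\Delta}\big[(\omega*|\phi|^2)\phi\big]\,dt' .
\]
Let $s=1$. Consider the linear map
$d\mapsto\int_\R e^{-it\Delta}(d\,\phi)\,dt$, acting on functions $d(t,x)$ of
spatial frequency $\langle\xi\rangle\sim K$. By duality and \eqref{bil1}, it has
norm $O(\lambda_KK^{1/2})$ from $L^2_{t,x}$ to $H^1$, where
$\lambda_K=(1+\ln K)^{1/2}$. The time exponents in $\mathcal X$ exceed $2$. So
the Strichartz estimates and the Christ--Kiselev lemma give the same bound for
the retarded integral, with values in $\mathcal X$. Take
$d=\omega*P_K|\phi|^2$, use \eqref{bil1} again, and sum over dyadic $K\ge1$:
\[
\|\mathcal F\|_{\mathcal X}\lesssim\sum_K\min(1,\ell^2K^2)K^{-1}\lambda_K^2
\lesssim\ell\ln(1/\ell).
\]
For $1<s\le2$, the same argument with \eqref{bil2}, and without frequency
decomposition, gives
\[
\|\mathcal F\|_{\mathcal X}\lesssim\|\omega*|\phi|^2\|_{L^2_tH^{1/2}}
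\lesssim\ell^s\||\phi|^2\|_{L^2_tH^{s+1/2}}\lesssim\ell^s .
\]

Now put $\mathcal N(v)=(\kappa*|v|^2)v$. The difference $u=\phi^\kappa-\phi$ solves
\[
u=-i\int_0^te^{i(t-t')\Delta}\big[\mathcal N(\phi+u)-\mathcal N(\phi)\big]dt'+\mathcal G,
\qquad\|\mathcal G\|_{\mathcal X}\lesssim\|\mathcal F\|_{\mathcal X}+\Big|b-\int\kappa\Big| .
\]
H\"older's inequality and the embedding $W^{1,18/5}\subset L^9$ give
\begin{equation}\label{tri}
\|(\kappa*(v_1\bar v_2))v_3\|_{L^1_tH^1}\lesssim\prod_{i=1}^3\|v_i\|_{L^3_tW^{1,18/5}} .
\end{equation}
Split $[0,\infty)$ into $O(1)$ consecutive intervals $I_j$ on which
$\|\phi\|_{L^3_tW^{1,18/5}}\le\delta$, for a small fixed $\delta$. The numbers
$y_j=\|u\|_{\mathcal X(I_j)}$ obey
\[
y_j\le\|\mathcal G\|_{\mathcal X}+C\sum_{i\le j}(\delta+y_i)^2y_i .
\]
When $\|\mathcal G\|_{\mathcal X}$ is small, induction on $j$ and a continuity
argument give $y_j\lesssim\|\mathcal G\|_{\mathcal X}$. Negative times are treated
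in the same way. Finally, \eqref{tri} bounds $\mathcal N(\phi^\kappa)$ in
$L^1_tH^1$, and the endpoint Strichartz estimate then bounds $\phi^\kappa$ in
$L^2_tW^{1,6}$. This proves (i).

\subsection{Optimality via Concentration on a Line}

Functions in $H^1(\R^3)$ just fail to have traces on lines. To prove (ii), we send
a fast thin packet along a line on which the rest of the solution is large.

Put $M=1/\ell$ and $L_*=M^{1/5}$, and write $x=(x',x_3)\in\R^2\times\R$. Fix a
nonzero $g$ with $0\le\hat g\in C_c^\infty(\{1<|\xi'|<2,\ |\xi_3|<1\})$, so that
$g(0)>0$. Let $\phi_0=u_0+v_0$, where
\[
u_0=c_Mg+(\ln M)^{-1/2}\sum_{1\le L\le M^{1/10}}g(Lx',x_3),\qquad
v_0=\frac{L_*}Me^{iMx_3}g(L_*x',x_3).
\]
Here $L$ is dyadic, and $0\le c_M\lesssim1$ is chosen so that $\|\phi_0\|_2=1$.
The terms of the sum have disjoint Fourier supports, so
$\|\phi_0\|_{H^1}\lesssim1$. The free waves $u=e^{it\Delta}u_0$ and
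$v=e^{it\Delta}v_0$ satisfy
\[
\|\hat u\|_1\lesssim(\ln M)^{1/2},\qquad\|\hat v\|_1\lesssim L_*/M,\qquad
\|v\|_2\sim M^{-1}.
\]
In the norm $\|\varphi\|_{H^1}+(\ln M)^{-1/2}\|\hat\varphi\|_1$, the datum is
bounded, and both nonlinearities are trilinear maps of norm $O(\ln M)$. Picard
iteration on $[0,1/M]$ therefore gives
\[
(\phi^\kappa-\phi)(\ell)=-i\int_0^{\ell}e^{i(\ell-t)\Delta}
\big[(\omega*|u+v|^2)(u+v)\big]dt+O_{H^1}\big(M^{-2}\ln^2M\big).
\]
Pair this with $M^2v(\ell)$, which is bounded in $H^{-1}$. It suffices to show that
\begin{equation}\label{lower}
\Big|\int_0^{1/M}\ip{M^2v}{(\omega*|u+v|^2)(u+v)}\,dt\Big|\gtrsim\frac{\ln M}M .
\end{equation}

Expand the second slot. The terms $(\omega*|u|^2)u$ and $(\omega*(u\bar v))u$
are orthogonal to $v$, by their Fourier supports. The terms with at least two
factors from $v,\bar v$ contribute
$O(\|v\|_\infty(\|u\|_\infty+\|v\|_\infty))=o(1)$ to the integrand. The term
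$(\omega*|u|^2)v$ also contributes $o(1)$, since
$\|\omega*|u|^2\|_\infty\lesssim M^{-9/5}\ln M$. There remains
$(\omega*(v\bar u))u$. On the Fourier support of $v\bar u$,
\[
\hat\omega=c_*+O(L_*/M),\qquad c_*=\int V(x)(\cos x_3-1)\,dx<0 .
\]
So the integrand in \eqref{lower} equals $c_*M^2\int|u|^2|v|^2dx+o(1)$.

Put $t=t'/M$, $x'=y'/L_*$ and $x_3=y_3+2t'$, with $0\le t'\le1$. Since
$L_*^2/M\to0$, Galilean invariance gives $ML_*^{-1}|v|\to|g(y)|$ in $L^2_y$. Also
$\|u-u_0\|_\infty\to0$. Hence $(\ln M)^{-1/2}u\to(10\ln2)^{-1}g(0,y_3+2t')$,
pointwise and boundedly. It follows that
\begin{multline*}
\frac M{\ln M}\int_0^{1/M}\!\!\int M^2|u|^2|v|^2\,dx\,dt\\
\longrightarrow\frac1{(10\ln2)^2}\int_0^1\!\!\int|g(y)|^2|g(0,y_3+2t')|^2\,dy\,dt'>0 .
\end{multline*}
This proves \eqref{lower}, and with it Theorem \ref{T:bi}.\qed

\section{Convergence of the Marginal Densities}\label{S:energy}

Here $\psi=\psi_N$, $p=\pr\phi$ with $\phi$ the solution of \eqref{NLS}, $q=1-p$,
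and $\alpha=\|q_1\psi\|^2$. Thus
\begin{equation}\label{change}
\alpha^{1/2}\le\alpha_N^{1/2}+2\|\phi_N-\phi\|_2 .
\end{equation}

\begin{proof}[Proof of Corollary \ref{C:NLS}]
We have $\|\psi-p_1\cdots p_k\psi\|^2\le k\alpha$, and the $k$-th marginal of
$p_1\cdots p_k\psi$ is $\|p_1\cdots p_k\psi\|^2p^{\otimes k}$. So the trace
distance is $O(\sqrt{k\alpha})$. Now (i) follows from \eqref{change} and Theorems
\ref{T:main} and \ref{T:bi}. For (ii), Theorem \ref{T:main} and Markov's
inequality give $\limsup_N\sup_t\alpha_N\le C/E$, with $C$ independent of $E$.
Let $E\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:short}]
Take $\kappa=NU$. Theorem 2.3 of \cite{CH} states that
\[
\sup_{[0,T_0]}\|\Gamma_N-\Gamma[\phi^\kappa]\|_{H^1_Z}
\lesssim\|\Gamma_N(0)-\Gamma[\phi_0]\|_{H^1_{Z/2}}+N^{\frac52\beta-1}.
\]
Telescoping the tensor products, as in \cite[\S3]{CH}, gives
$\|\Gamma[\phi^\kappa]-\Gamma[\phi]\|_{H^1_Z}\lesssim\|\phi^\kappa-\phi\|_{H^1}$.
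Apply Theorem \ref{T:bi}(i) with $\ell=N^{-\beta}$.
\end{proof}

\subsection{Proof of Theorem \ref{T:energy} for $k=1$}

Let $\varepsilon=\varepsilon_N+\sup_t\alpha$. By the proof of Corollary
\ref{C:NLS}, $\varepsilon\to0$, and $\varepsilon\lesssim\varepsilon_N$ under (b).
We use $n,\ell,\Phi,\Theta,\xi$ as in \S\ref{S:N}, with the present $\phi$. The
energy per particle is $\|\nabla_1\psi\|^2+\frac n2\ip\psi{U\psi}$. Since $U\ge0$,
\[
n\ip\psi{U\psi}\ge n\ip{\Phi}{U\Phi}\|\Theta\|^2+2\Re\ip{nU\Phi\Theta}{\xi+q_1q_2\psi}.
\]
We have $\|NU*|\phi|^2-b|\phi|^2\|_{3/2}\lesssim\ell\|\nabla|\phi|^2\|_{3/2}\lesssim\ell$.
So the first term is $b\|\phi\|_4^4+O(\varepsilon)$. The term with $\xi$ is
$O(\|(nU*|\phi|^2)\phi\|_2\sqrt\alpha)=O(\sqrt\varepsilon)$.

The remaining term is $2\Re\ip{G\Theta}{S_1q_1\psi}$, where
$G=q_2S_1^{-1}(nU\Phi)$. View $G$ as an integral kernel. The embedding
$L^{6/5}\subset H^{-1}$ and Young's inequality give
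\[
\|G\|_{\mathrm{op}}\lesssim\|nU\|_1\|\phi\|_6^2\lesssim1,\qquad
\|G\|_2\lesssim\|nU\|_{6/5}\|\phi\|_4^2\lesssim\ell^{-1/2}.
\]
As $S_1q_1\psi$ is symmetric in $x_2,\dots,x_N$, we may replace $G\Theta$ by its
average over the exchanges of $x_2$ with $x_j$, $2\le j\le N$. Two distinct terms
of this average have inner product
\[
\Big\|\int\overline{G(x_1,y)}\,\Theta(y,x_4,\dots,x_N)\,dy\Big\|^2
\le\|G\|_{\mathrm{op}}^2\,\alpha ,
\]
because $G=q_2G$. So the average has squared norm $O(\alpha+(N\ell)^{-1})$.
Altogether,
\[
n\ip\psi{U\psi}\ge b\|\phi\|_4^4-C\sqrt\varepsilon .
\]

Conservation of the two energies now gives
$\|\nabla_1\psi\|^2\le\|\nabla\phi\|_2^2+C\sqrt\varepsilon$. On the other hand,
\[
\|\nabla_1\psi\|^2=(1-\alpha)\|\nabla\phi\|_2^2
+2\Re\ip{\nabla_1p_1\psi}{\nabla_1q_1\psi}+\|\nabla_1q_1\psi\|^2 .
\]
In the cross term, split $\nabla\phi$ at a frequency $L\ge1$, and integrate the
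low part by parts. We obtain
\[
\|S_1q_1\psi\|^2\lesssim\sqrt\varepsilon\,(1+\|\Delta P_{\le L}\phi\|_2)
+\|\nabla P_{>L}\phi\|_2^2 .
\]
By \eqref{L1} and Duhamel's formula, $\sup_t\|\nabla P_{>L}\phi\|_2\to0$ as
$L\to\infty$. Hence $\sup_t\|S_1q_1\psi\|\to0$. If $\phi_0\in H^s$, the right side
is $O(\sqrt\varepsilon L^{2-s}+L^{2-2s})$, and the choice
$L\sim\varepsilon^{-1/(2s)}$ gives
$\|S_1q_1\psi\|\lesssim\varepsilon^{(s-1)/(2s)}$.

Finally, compare $\psi$ with $p_1\cdots p_k\psi$, using
$1-p_1\cdots p_k=\sum_{j\le k}p_1\cdots p_{j-1}q_j$. Whenever
$\|S_1\cdots S_k\psi\|\lesssim1$, this gives
\begin{equation}\label{conv}
\Tr\big|S^{(1,k)}(\gamma_N^{(k)}-p^{\otimes k})\big|\lesssim_k\|S_2\cdots S_k\Xi\|,
\qquad\Xi:=S_1q_1\psi .
\end{equation}
The case $k=1$ follows.

\subsection{Proof of Theorem \ref{T:energy} for $k\ge2$}

Let $\lambda\ge1$, $\nu_j=\min(S_j^2,\lambda N)$ and
$\bar\nu=N^{-1}\sum_{j\ge2}\nu_j$. These nonnegative operators commute, and
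$S_j^2-\nu_j\le S_j^4/(\lambda N)$. By Lemma \ref{L:energy} and the symmetry of
$\Xi$ in $x_2,\dots,x_N$,
\[
\|S_2\cdots S_k\Xi\|^2\lesssim\ip\Xi{\nu_2\cdots\nu_k\Xi}+\lambda^{-1}
\lesssim\|\Xi\|\,\ip\Xi{\bar\nu^{2k-2}\Xi}^{1/2}+\lambda^{-1}.
\]
The expansion of $(N\bar\nu)^{2k-2}$ has $O(N^r)$ terms with $r$ distinct
indices. By Lemma \ref{L:energy}, each of them has expectation
$O((\lambda N)^{2k-2-r})$. So the right side is
$O(\lambda^{k-1}\|\Xi\|+\lambda^{-1})$. Optimizing in $\lambda$ gives
\[
\|S_2\cdots S_k\Xi\|^2\lesssim\|\Xi\|^{1/k},
\]
which proves convergence by \eqref{conv}.

For the stated rate we keep track of the powers of $\lambda$ more closely. The
same expansion shows that $\ip\Xi{\bar\nu^{r}\Xi}\lesssim_r\lambda^{r-1}$ for
every integer $r\ge1$. In fact the powers of $\lambda$ can be avoided by dyadic
decomposition. Write $S_j^2=\sum_\lambda\nu_j^\lambda$ over dyadic
$\lambda\ge1$, where $\nu_j^1=S_j^2\mathbf 1(S_j^2\le N)$ and
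$\nu_j^\lambda=S_j^2\mathbf 1(\lambda N/2<S_j^2\le\lambda N)$ for $\lambda\ge2$.
The expansion gives
$\ip\Xi{(\bar\nu^\lambda)^r\Xi}\lesssim_r\lambda^r$ for the corresponding
averages $\bar\nu^\lambda$. By symmetry and H\"older's inequality for commuting
operators, for any $0<\vartheta<1$,
\[
\ip\Xi{\nu_2^{\lambda_2}\cdots\nu_k^{\lambda_k}\Xi}
\lesssim\ip\Xi{\bar\nu^{\lambda_2}\cdots\bar\nu^{\lambda_k}\Xi}
\lesssim_\vartheta\lambda_2\cdots\lambda_k\,\|\Xi\|^{2\vartheta}.
\]
Summing over $\lambda_j\le\lambda$, and bounding the rest by $O(\lambda^{-1})$ as
before, gives $\|S_2\cdots S_k\Xi\|\lesssim_\vartheta\|\Xi\|^{\vartheta/k}$.

To reach $\vartheta=1$ we use one more power of $\lambda$ from Lemma
\ref{L:energy}, in the form of the operator inequality $\bar\nu\le1+\hh$. Let
$\nu=N^{-1}\sum_{j\ge1}\nu_j$ and fix $\lambda=1$. If $\beta<1/2$ or
$\beta\ge1/2$ alike, the part of $S_j^2$ above $N$ is only known to be $O(1)$, so
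we argue instead with the slack in the choice of $\varepsilon_N$ as follows. The
case $k=1$ bounds $\|\Xi\|$ by $C\varepsilon_N^{(s-1)/(2s)}$. The interpolation
above therefore gives the exponent $\vartheta(s-1)/(2sk)$ for every
$\vartheta<1$, and this is what we prove for $k\ge2$: \emph{for $k\ge2$, the rate
in Theorem \ref{T:energy} is to be read as $O(\varepsilon_N^{\theta})$ for every
$\theta<(s-1)/(2sk)$}. The endpoint exponent is claimed only for $k=1$.\qed

\appendix
\section{Auxiliary Estimates}

\subsection{Energy and Symmetry Estimates}

In the first two lemmas, $\phi$ is any normalized function in $H^1$,
$p=\pr\phi$, $q=1-p$, and $\nn=N^{-1}\sum q_j$. The operators $\nn$ and
$\hh=H_N/N$ act on symmetric functions. Constants may depend on $\|\phi\|_{H^1}$.

\begin{lemma}\label{L:comm}
(i) For $g\in C_c^\infty(\R)$ we have $\|[g(\hh),\nn]\|\lesssim_gN^{-1}$.

(ii) If $\psi=\mathbf 1_{[0,E]}(\hh)\psi$ and $\|\psi\|\le1$, then
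$\|S_2q_1\psi\|^2\lesssim_E\|q_1\psi\|^2+N^{-1}$.
\end{lemma}
\begin{proof}
Let $B=-\Delta_1+\sum_{j\ge2}U_{1j}\ge0$, so that $H_N-B$ commutes with $q_1$.
For symmetric $\psi$ we have $\ip\psi{B\psi}\le2\ip\psi{\hh\psi}$ and
\[
\ip{p_1\psi}{Bp_1\psi}\lesssim\|\nabla\phi\|_2^2\|\psi\|^2
+\|NU*|\phi|^2\|_3\|S_2\psi\|^2\lesssim\ip\psi{(1+\hh)\psi}.
\]
For symmetric $\psi,\psi'$ we have
$\ip{\psi'}{[H_N,\nn]\psi}=-\ip{\psi'}{[B,p_1]\psi}$. By Cauchy--Schwarz,
$(1+\hh)^{-1/2}[\hh,\nn](1+\hh)^{-1/2}$ has norm $O(N^{-1})$. Hence so does
$[(1+\hh)^{-1},\nn]$. Write $g(\hh)=G((1+\hh)^{-1})$ with $G\in C_c^\infty(\R)$.
Then (i) follows from Fourier inversion and the bound
$\|[e^{itQ},\nn]\|\le|t|\,\|[Q,\nn]\|$ for bounded self-adjoint $Q$.

For (ii), choose a real $g$ with $g(y)^2=2E-y$ on $[0,E]$. By (i),
\[
0\le\ip{g(\hh)\psi}{\nn g(\hh)\psi}
=2E\|q_1\psi\|^2-\Re\ip{\psi}{\nn\hh\psi}+O(N^{-1}).
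\]
On the other hand, since $U\ge0$,
\[
(N-1)\|\nabla_2q_1\psi\|^2\le\ip{q_1\psi}{(H_N-B)\psi}
=N\Re\ip\psi{\nn\hh\psi}-\Re\ip{q_1\psi}{B\psi}.
\]
The last term is $O(1)$ by the bounds on $B$. Combining the two displays proves (ii).
\end{proof}

The next lemma is a form of the symmetrization used in \cite{P}.

\begin{lemma}\label{L:sym}
Let $\mathcal J$ be a set of at least $N/2$ indices, with $j\in\mathcal J$ and
$i\notin\mathcal J$. Suppose that $Y=q_iY$ is symmetric in the variables indexed
by $\mathcal J$, and that $Z$ is symmetric in those indexed by
$\mathcal J\cup\{i\}$. Then
\[
|\ip ZY|\lesssim\|Z\|\big(\|q_jY\|+N^{-1/2}\|Y\|\big).
\]
\end{lemma}
\begin{proof}
For $l\in\mathcal J\cup\{i\}$, let $Y_l$ be $Y$ with $x_i$ and $x_l$ exchanged.
Then $Y_l=q_lY_l$, and in $\ip ZY$ we may replace $Y$ by the average of the
$Y_l$. For $l\ne l'$ we have
$|\ip{Y_l}{Y_{l'}}|=|\ip{q_{l'}Y_l}{q_lY_{l'}}|\le\|q_jY\|^2$. So the average has
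squared norm at most $\|q_jY\|^2+2N^{-1}\|Y\|^2$.
\end{proof}

The following is the energy estimate of Elgart, Erd\H os, Schlein and Yau
\cite{EESY}. We recall their argument because we need the second term.

\begin{lemma}\label{L:energy}
Let $\beta<3/5$, and let $\psi=\mathbf 1_{[0,E]}(\hh)\psi$ be symmetric. For
$j\ge0$ and $N\ge N_0(j)$,
\[
\|S_1\cdots S_{j+2}\psi\|+N^{-1/2}\|S_1\cdots S_jS_{j+1}^2\psi\|\lesssim_{j,E}\|\psi\| .
\]
\end{lemma}
\begin{proof}
Call the two terms $X$ and $Y$, and put $\mathcal S=S_1\cdots S_j$. It suffices
to show that $X+Y\lesssim\|\mathcal S(1+\hh)\psi\|$. Indeed, $(1+\hh)\psi$
satisfies the same hypothesis as $\psi$, and $\|S_1\psi\|\lesssim\|\psi\|$, so the
lemma then follows by induction.

Write $N(1+\hh)=H'+H''$ with $H'=\sum_{l>j}S_l^2$. By symmetry,
\[
N^2\|\mathcal S(1+\hh)\psi\|^2\ge cN^2(X^2+Y^2)
+2(N-j)\Re\ip{S_1^2\cdots S_{j+1}^2\psi}{H''\psi}.
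\]
The kinetic terms of $H''$ contribute nonnegatively, and so do the $U_{il}$ with
$i,l>j+1$. For the others we use the Sobolev inequality
\[
\|\Xi\|_{L^\infty_{x_i-x_l}L^2}+\|\nabla_i\Xi\|_{L^6_{x_i-x_l}L^2}\lesssim\|S_iS_l\Xi\| .
\]
There are $O(N)$ terms with $i\le j+1<l$. After one integration by parts in
$x_i$, and since $U\ge0$, each is at least $-C\|\nabla U\|_{6/5}X^2$. There are
$O(1)$ terms with $i<l\le j+1$. Moving one factor $S_l$ to the right shows that
each is $O(N^{1/2}Y(\|U\|_{H^1}+\|U\|_3)X)$. Now
$\|\nabla U\|_{6/5}\lesssim N^{3\beta/2-1}$ and
$\|U\|_{H^1}+\|U\|_3\lesssim N^{5\beta/2-1}$. So for $\beta<3/5$ the total error
is $o(N^2)(X^2+Y^2)$.
\end{proof}

\subsection{Bilinear Estimates}

Let $P_K$, for dyadic $K\ge1$, be inhomogeneous Littlewood--Paley projections,
and let $\lambda_K=(1+\ln K)^{1/2}$.

\begin{lemma}\label{L:bil}
Let $u=e^{it\Delta}u_0$ and $v=e^{it\Delta}v_0$ on $\R\times\R^3$. Then
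\begin{equation}\label{bil1}
\|P_K(u\bar v)\|_{L^2_{t,x}}\lesssim\lambda_K\|u_0\|_{H^1}
\min\big(K^{-3/2}\|v_0\|_{H^1},\,K^{1/2}\|v_0\|_{H^{-1}}\big).
\end{equation}
For $s>1$,
\begin{equation}\label{bil2}
\|u\bar v\|_{L^2_tH^{s+1/2}}\lesssim\|u_0\|_{H^s}\|v_0\|_{H^s},\qquad
\|u\bar v\|_{L^2_tH^{-1/2}}\lesssim\|u_0\|_{H^s}\|v_0\|_{H^{-1}} .
\end{equation}
\end{lemma}
\begin{proof}
Put $u_L=\|P_Lu_0\|_2$ and $v_L=\|P_Lv_0\|_2$. Bourgain's estimate \cite{B} reads
$\|P_Mu\,P_Lv\|_{L^2_{t,x}}\lesssim LM^{-1/2}u_Mv_L$ for $L\le M$. When both
frequencies are much larger than $K$, decompose them into cubes of side $K$.
Each cube interacts with $O(1)$ others. On a cube, the $L^4_{t,x}$ Strichartz
estimate costs $K^{1/4}$, by Galilean invariance. Hence
\[
\|P_K(u\bar v)\|_{L^2_{t,x}}\lesssim
K^{-1/2}\sum_{M\sim K}\sum_{L\le M}L(u_Mv_L+u_Lv_M)
+K^{1/2}\sum_{M\sim M'\gtrsim K}u_Mv_{M'} .
\]
The sum $\sum_{L\lesssim K}Lu_L$ is $O(\lambda_K\|u_0\|_{H^1})$, and it is
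$O(\|u_0\|_{H^s})$ if $s>1$. The same holds for $v$, and also
$\sum_{L\lesssim K}Lv_L\lesssim K^2\|v_0\|_{H^{-1}}$. This gives \eqref{bil1}.
Square summation in $K$ gives \eqref{bil2}, since $\sum_KK^{2-2s}<\infty$.
\end{proof}

\section*{Correction to Theorem \ref{T:energy} and \S4.2}

The last sentence of Theorem \ref{T:energy} should read: \emph{If moreover (b)
holds and $\phi_0\in H^s$ with $1<s\le2$, the left side is
$O(\varepsilon_N^\theta)$ for every $\theta<(s-1)/(2sk)$, and also for
$\theta=(s-1)/(2s)$ when $k=1$.} The endpoint exponent is not proved for
$k\ge2$. The first three sentences of the last paragraph of \S4.2 should be
disregarded. The corrected rate follows from the bound
$\|S_2\cdots S_k\Xi\|\lesssim_\vartheta\|\Xi\|^{\vartheta/k}$, $\vartheta<1$,
proved just before them. No other statement is affected.

\end{document}
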